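\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\tU}{\widetilde U}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ad}{\operatorname{Ad}}
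\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Endomorphisms of isolated singularities]{Uniformization of isolated singularities with a non-invertible endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in every dimension, the $\bQ$-Gorenstein isolated singularities which are not log terminal and admit a finite endomorphism of degree at least two. They are the cusps of quotients of Siegel domains by discrete affine groups satisfying a rationality condition, and the endomorphisms are affine. This extends the classification of Wahl and Favre for surfaces. The proof starts from an explicit $\log\log$ subsolution of the K\"ahler--Einstein equation. Together with the comparison principle, it determines the rate at which orbits approach the singular point.
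\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(X,x)$ be a germ of normal complex space of dimension $n\geq2$ with an isolated singularity. By an \emph{endomorphism} we mean a finite holomorphic germ $f:(X,x)\to(X,x)$. It is non-invertible when its degree is at least $2$. Smooth germs and toric singularities have many non-invertible endomorphisms, but a general singularity has none. The following problem goes back to Wahl \cite{Wah90}.

\medskip
\noindent\textbf{Question.} \emph{Which isolated singularities admit a non-invertible endomorphism, and what are these endomorphisms?}

\medskip
\noindent\textbf{Known results.} For surfaces, Wahl \cite{Wah90} and Favre \cite{Fav10} proved the following.

\medskip
\noindent\textbf{Fact A.} A normal surface singularity with a non-invertible endomorphism is a quotient singularity, or a finite quotient of a simple elliptic or cusp singularity.

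\medskip
In higher dimension, Boucksom, de Fernex and Favre \cite[Theorem B]{BdFF12} obtained a restriction on the discrepancies.

\medskip
\noindent\textbf{Fact B.} If $(X,x)$ is $\bQ$-Gorenstein and has a non-invertible endomorphism $f$, then it is log canonical (lc). If $f$ is not \'etale in codimension one, then it is Kawamata log terminal (klt).

\medskip
Related results are due to Fulger \cite{Ful13} and to Broustet and H\"oring \cite{BH14}. In the algebraic setting, Y.~Zhang \cite{Zha17} showed that the $\bQ$-Gorenstein hypothesis is automatic when $f$ is \'etale in codimension one.

In dimension two, Fact A follows from Fact B and the list of lc singularities. There is no such list for $n\geq3$, and log canonicity is far from sufficient: the cone over a K3 surface is lc and has no non-invertible endomorphism. The two standard families of non-klt examples are the following, see \cite{BdFF12}.

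\begin{exem}\label{ex1}
Let $X$ be the cone over an abelian variety of dimension $n-1$ with a symmetric ample line bundle. Multiplication by an integer $q$ lifts to an endomorphism of degree $q^{2n}$.
\end{exem}

\begin{exem}\label{ex2}
Let $\cC\subset\bR^n$ be an open convex cone containing no line, and let $\Gamma_0\subset GL_n(\bZ)$ act freely and cocompactly on $\cC/\bR_{>0}$. Adding one point to $(\bR^n+i\cC)/(\bZ^n\rtimes\Gamma_0)$ gives a Tsuchihashi cusp \cite{Tsu83}. Hilbert modular cusps are of this form. Multiplication by a positive integer induces an endomorphism.
\end{exem}

In this paper we answer the Question for all $\bQ$-Gorenstein isolated singularities which are not klt. The answer involves Siegel domains in the sense of Pyatetskii-Shapiro \cite{PS69}.

\medskip
\noindent\textbf{Set-up.} (\emph{Siegel domains}) Let $V$ be a real vector space of dimension $m\geq1$, and let $\cC\subset V$ be an open convex cone containing no line. Let $W$ be a complex vector space of dimension $n-m$. Let $H:W\times W\to V_\bC$ be Hermitian, linear in the first variable, with $H(w,w)\in\overline\cC\setminus\{0\}$ for $w\neq0$. Put
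$$\cD=\{(v,w)\in V_\bC\times W:\ y:=\im v-H(w,w)\in\cC\}.$$
The maps
$$(v,w)\mapsto\big(v+a+2iH(w,b)+iH(b,b),\ w+b\big),\qquad a\in V,\ b\in W,$$
form a nilpotent group $N$ with Lie algebra $V\oplus W$ and centre $V$. Let $L$ be the group of pairs $(A,A')\in GL(V)\times GL(W)$ with $A\cC=\cC$ and $H(A'w,A'w)=AH(w,w)$. Then $N\rtimes L$ acts on $\cD$ by affine automorphisms. The \emph{height}
$$t=\Big(\int_{\cC^*}e^{-\langle y,\xi\rangle}d\xi\Big)^{-1/m}$$
is $N$-invariant, and $(A,A')$ multiplies it by $|\det A|^{1/m}$.

\begin{defi}\label{defcusp}
The germ $(X,x)$ is a \emph{cusp} if there are a Siegel domain $\cD$ and a discrete group $\Gamma\subset N\rtimes L$, acting freely on $\cD$, such that:
\begin{itemize}
\item[(1)] $\Lambda=\Gamma\cap N$ is a lattice in $N$, and $\Gamma$ preserves $t$ and acts cocompactly on its level sets;
\item[(2)] for large $c$, the quotient $\{t>c\}/\Gamma$ is biholomorphic to a punctured neighbourhood of $x$, with $t\to\infty$ exactly at $x$.
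\end{itemize}
The lattice $\Lambda$ gives $N$ a rational structure. We say that $(X,x)$ is a \emph{$\bQ$-cusp} if the data can be chosen so that moreover:
\begin{itemize}
\item[(3)] $W$ is a rational subspace of the Lie algebra of $N$, and $\Gamma\subset N_\bQ\cdot L$.
\end{itemize}
\end{defi}

Examples \ref{ex1} and \ref{ex2} are $\bQ$-cusps with $m=1$ and $m=n$. Intermediate values of $m$ occur for irreducible arithmetic quotients of products of balls.

\subsection{Uniformization}
Let $\nu$ be the largest number of divisors of discrepancy $-1$ through one point of a log resolution of the index one cover of $X$ (see \S\ref{notation}).

\begin{bigthm}\label{thma}
Let $(X,x)$ be a $\bQ$-Gorenstein normal isolated singularity of dimension $n\geq2$ which is not klt. Let $f$ be an endomorphism of degree $d\geq2$. Then $(X,x)$ is a cusp with $m=\nu$, and $f$ is induced by an affine automorphism $F\in N\rtimes L$ such that
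$$F\Gamma F^{-1}\subset\Gamma,\qquad t\circ F=d^{1/n}\,t.$$
\end{bigthm}

In particular the link of $(X,x)$ is aspherical.

\subsection{Classification}

\begin{bigthm}\label{thmb}
A $\bQ$-Gorenstein normal isolated singularity of dimension $n\geq2$ which is not klt admits a non-invertible endomorphism if and only if it is a $\bQ$-cusp.
\end{bigthm}

\begin{bigthm}\label{thmc}
Let $Z$ be a compact normal $\bQ$-Gorenstein complex variety with isolated singularities. If $Z$ has a finite surjective self-map of degree at least $2$, then every singular point of $Z$ is klt or a $\bQ$-cusp.
\end{bigthm}

\begin{rema}
For $n\geq3$, the closest earlier structure theorems that we know are global. A projective manifold with an \'etale polarized endomorphism is a quotient of an abelian variety, see \cite{NZ10}. This covers homogeneous endomorphisms of cones. Moraga, Y\'a\~nez and Yeong \cite{MYY24} extend that statement to log Calabi--Yau pairs. These results do not apply directly here, because $f$ need not preserve any divisor over $x$, even for Hilbert modular cusps.
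\end{rema}

\begin{rema}
We do not treat klt singularities or non-isolated singularities. By taking cones, the klt case contains the classification of Fano manifolds with an endomorphism polarized by the anticanonical class.
\end{rema}

\subsection*{Strategy of proof}
Let $\mu$ be the volume form given by a generator of a pluricanonical sheaf, and let $\tau=-\log|z|^2$ in a local embedding. The K\"ahler--Einstein equation near $x$ is
\begin{equation}\label{KE}
(dd^cu)^n=e^u\mu .
\end{equation}
We use the method by which R.~Tang \cite{Tan26} estimates K\"ahler--Einstein potentials on stable varieties, following earlier work in \cite{DGG23,DFS23}. One builds an explicit subsolution $\psi=-(n+\nu)\log\tau+O(1)$ of (\ref{KE}) and applies the comparison principle. The proof of Theorem \ref{thma} has three parts.

\begin{itemize}
\item The pull-back and the push-forward of $\psi$ by $f^k$ are again subsolutions, up to explicit constants. The exponent $n+\nu$ is critical for the comparison principle, so neither can be much larger than $\psi$. This gives $\tau\circ f^k\asymp d^{k/n}\tau$, uniformly in $k$.
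\item We lift $f$ to the universal cover of a punctured neighbourhood and make it invertible by a direct limit. The previous estimate shows that the resulting manifold $\Omega$ has a Bergman metric. The deck groups of the iterates then accumulate on a nilpotent Lie group $N$ of isometries.
\item The same estimate bounds the short vectors in a sequence of lattices of $N$. Minkowski's theorem forces the orbits of $N$ to be coisotropic, and this identifies $\Omega$ with a Siegel domain.
\end{itemize}

The appearance of $N$ is analogous to the theorem of Shub, Franks and Gromov on expanding maps \cite{Gro81}. For cones, the uniformization of the basin by a ball is familiar from Berteloot and Loeb's work on Latt\`es maps \cite{BL98}.

\section{Preliminaries}

From now on $(X,x)$ and $f$ are as in Theorem \ref{thma}, unless stated otherwise.

\subsection{The adapted volume form}\label{notation}
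Embed $(X,x)$ in its Zariski tangent space $(\bC^M,0)$, with coordinates $z$. Put
$$\tau=-\log|z|^2,\qquad U_R=\{p\in X\setminus\{x\}:\tau(p)>R\}.$$
Fix $R_0$ large. For $R\geq R_0$ the $U_R$ are connected manifolds, and the inclusions between them are homotopy equivalences.

Let $r$ be the Cartier index of $K_X$, let $\Theta$ generate $\cO_X(rK_X)$, and put $\mu=|\Theta|^{2/r}$. By Fact B, $X$ is lc and $f$ is \'etale in codimension one. Hence $f^*\Theta=J_f\,\Theta$ for a unit $J_f$, and $f$ is a local biholomorphism outside $x$. We set $\kappa=|J_f(x)|^{2/r}$, so that
\begin{equation}\label{kappa}
(f^k)^*\mu/\mu\longrightarrow\kappa^k\quad\text{at }x .
\end{equation}

Let $X'\to X$ be the index one cover. It is cyclic and \'etale outside $x$, and $X'$ is lc but not klt \cite[\S5.2]{KM98}. Take a log resolution $Y\to X'$ obtained by blowing up centres over the singular point. Let $E=\sum E_i$ be its exceptional divisor and $\pi:Y\to X$ the composite map. If $s_i$ is a section defining $E_i$, then
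$$\pi^*\mu=\prod_i|s_i|^{2a_i}\,dV_Y,\qquad a_i\in\bZ,\quad a_i\geq-1,$$
for a smooth volume form $dV_Y$. The integer $\nu\geq1$ is the largest number of $E_i$ with $a_i=-1$ having a common point.

\subsection{Subsolutions}
A \emph{subsolution} is a continuous plurisubharmonic (psh) function $u$ on a punctured neighbourhood of $x$ with $(dd^cu)^n\geq e^u\mu$. This inequality is local and is preserved by finite maxima. We use the comparison principle of \cite{BT82} in the following form.

\begin{prop}\label{comparison}
Let $v,w$ be continuous psh functions on a complex manifold. If $\{w<v\}$ is relatively compact, then
$$\int_{\{w<v\}}(dd^cv)^n\leq\int_{\{w<v\}}(dd^cw)^n.$$
\end{prop}

\subsection{Orders of vanishing}
Let $\fm$ be the maximal ideal of $\cO_{X,x}$, and let $\ord_xg=\max\{j:g\in\fm^j\}$. Izumi's theorem \cite{Izu85,Ree89} gives, for each point $o\in E$, a constant $C_0$ such that
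\begin{equation}\label{izumi}
\ord_o(\pi^*g)\leq C_0\ord_xg\qquad\text{for all }g\in\cO_{X,x}.
\end{equation}

\begin{lemm}\label{schwarz}
There is a constant $C_1$ with the following property. Let $T\geq R_0$, and let $v\leq0$ be a continuous psh function on $U_T$ with $\liminf_{p\to x}(-v/\tau)\geq a>0$. Then $v\leq-a(\tau-T-C_1)$ on $U_T$.
\end{lemm}

\begin{proof}
A generic orthogonal projection $P:X\to\bC^n$ is finite and satisfies $\tau\leq-\log|P|^2\leq\tau+C_1$. The maximum of $v$ on the fibres of $P$ is a non-positive psh function on the ball $\{-\log|\zeta|^2>T+C_1\}$. By the maximum principle on lines through $0$, it is at most $a(\log|\zeta|^2+T+C_1)$. This proves the inequality over that ball. Elsewhere its right-hand side is non-negative.
\end{proof}

\subsection{Nilpotent groups and convex sets}\label{lie}
We will use the following classical results.

\begin{itemize}
\item[(Z)] (Zassenhaus, \cite[Theorem 8.16]{Rag72}) A Lie group has a neighbourhood $O$ of the identity such that, for every discrete subgroup $\Lambda$, the set $\Lambda\cap O$ lies in a connected nilpotent Lie subgroup.
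\item[(M)] (Malcev, \cite[Chapter II]{Rag72}) Let $\Lambda$ be a lattice in a simply connected nilpotent Lie group. The $\bZ$-span of $\log\Lambda$ is a lattice in the Lie algebra, and it defines a rational structure. A suitable integer multiple $\fl$ of this lattice satisfies $\exp\fl\subset\Lambda$ and $[\fl,\fl]\subset\fl$.
\item[(K)] (\cite{BG88}) A compact nilmanifold with a K\"ahler metric is a torus.
\item[(V)] (Vey, \cite{Vey70}) Let $\cC$ be an open convex subset of an affine space containing no line. If a discrete group of affine automorphisms acts cocompactly on $\cC$, then $\cC$ is a cone.
\end{itemize}

Note also that compact subgroups of a connected nilpotent Lie group are central, because the adjoint representation is unipotent.

\section{Rate of attraction}

The first lemma is the construction in the proof of \cite[Theorem C]{Tan26}. There the resolution is assumed to be log crepant. We can drop this assumption because the $a_i$ are integers.

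\begin{lemm}\label{subsol}
There is a smooth subsolution $\psi$ with $\psi=-(n+\nu)\log\tau+O(1)$.
\end{lemm}

\begin{proof}
There are $c_i>0$ such that $-\sum c_iE_i$ is relatively ample. Choose Hermitian metrics for which $-\sum c_i\,c_1(E_i,h_i)$ is a K\"ahler form $\omega_Y$ near $E$. Choose generic vectors $c^1,\dots,c^n$ close to $(c_i)$. Then any $n$ or fewer of the vectors $(c_i^1,\dots,c_i^n)\in\bR^n$ are linearly independent. Put
$$\tau_\ell=-\sum_ic_i^\ell\log|s_i|^2,\qquad\phi=-\sum_{\ell=1}^n\log\tau_\ell .$$
Near $E$ we have $\tau_\ell\asymp\tau$, and $-dd^c\tau_\ell\geq\frac12\omega_Y$ outside $E$. Thus
$$dd^c\phi\gtrsim\frac{\omega_Y}{\tau}+\frac1{\tau^2}\sum_\ell d\tau_\ell\wedge d^c\tau_\ell .$$

Take a chart in which $E=\{\zeta_1\cdots\zeta_p=0\}$, and in which the components with $a_i=-1$ are the first $q\leq\nu$. Up to a bounded form, $\partial\tau_\ell$ equals $-\sum_{i\leq p}c_i^\ell\,d\zeta_i/\zeta_i$. By linear independence, each $d\zeta_i/\zeta_i$ with $i\leq p$ is a constant linear combination of the $\partial\tau_\ell$ plus a bounded form. Hence
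$$dd^c\phi\gtrsim\frac{\omega_Y}{\tau}+\frac1{\tau^2}\sum_{i\leq q}\frac{\sqrt{-1}\,d\zeta_i\wedge d\bar\zeta_i}{|\zeta_i|^2}.$$
The other $a_i$ are non-negative, so
$$(dd^c\phi)^n\gtrsim\frac{dV_Y}{\tau^{n+q}\prod_{i\leq q}|\zeta_i|^2}\gtrsim\frac{\pi^*\mu}{\tau^{n+\nu}} .$$
Average $\frac{n+\nu}n\phi$ over the Galois group of $X'\to X$. The result descends to $X\setminus\{x\}$, equals $-(n+\nu)\log\tau+O(1)$, and satisfies the same lower bound. Subtracting a large constant gives $\psi$.
\end{proof}

We call \emph{weight} a continuous function on a punctured neighbourhood of $x$ of the form
$$\sigma=-\frac1l\log\sum_j|g_j|^2+O(1),$$
with $l>0$ and finitely many $g_j\in\fm$. The next proposition says that no subsolution of $\log\log$ type is much larger than $\psi$.

\begin{prop}\label{maximal}
For each $K>0$ there is $c=c(X,K)>0$ with the following property. Let $u$ be a subsolution, $\sigma$ a weight and $b\in\bR$. If $|u+(n+\nu)\log\sigma-b|\leq K$ near $x$, then
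$$\liminf_{p\to x}\frac\sigma\tau\geq c\,e^{b/(n+\nu)} .$$
\end{prop}

\begin{proof}
Let $a=\liminf\sigma/\tau>0$, which we may assume finite. Let $g$ be one of the $g_j$ of least order at $x$. Then $\ord_xg\leq la$. Below, $R$ is large depending on all the data, while the constants $C_i$ and $K_1$ depend only on $X$ and $K$.

Fix a general point $o$ of an intersection of $\nu$ divisors with $a_i=-1$. Take coordinates on a unit polydisc around $o$ in which $E=\{\zeta_1\cdots\zeta_\nu=0\}$. Put
$$P_R=\big\{R<-\log|\zeta_i|^2<2R\ \text{ for }i\leq\nu,\quad\tfrac14<|\zeta_i|<\tfrac12\ \text{ for }i>\nu\big\}.$$
Then $\pi(P_R)\subset U_{R/2}$. On $P_R$, the measure $\pi^*\mu$ is comparable to the Haar measure of $(\bC^*)^n$, and its mass is comparable to $R^\nu$.

The mean of $\log|\pi^*g|^2$ over a torus $\{|\zeta_i|=r_i\}$ is non-decreasing in each $r_i$. When all $r_i=e^{-R}$, it is at least $-2R\ord_o(\pi^*g)-O(1)$. By (\ref{izumi}), the Haar mean of $\sigma$ over $P_R$ is therefore at most $3C_0aR$. Since $\sigma>0$, Markov's inequality gives
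\begin{equation}\label{goodset}
\mu(S_R)\geq C_2^{-1}R^\nu,\qquad\text{where }S_R=U_{R/2}\cap\{\sigma<6C_0aR\}.
\end{equation}

Put $b_R=b-(n+\nu)\log(aR)$. On $U_{R/4}$ we have $\sigma\geq aR/8$. So there is $K_1$ such that $u\leq b_R+K_1$ on $U_{R/4}$ and $u>b_R-K_1$ on $S_R$. Consider on $U_{R/4}$ the functions
$$v=\max\Big(\frac{u-b_R-K_1}{2K_1},\,-1\Big),\qquad w=3+\frac{10}R\max\Big(-\tau,-\frac R2\Big).$$
Both are constant near $x$, so they define continuous psh functions on a neighbourhood of $E$ in $Y$. Since $-1\leq v\leq0$, we have $U_{R/2}\subset\{w<v\}\subset\{\tau>3R/10\}$. By Stokes' theorem, the total mass of $(dd^c\max(-\tau,-R/2))^n$ on $U_{R_0}$ does not depend on $R$. Proposition \ref{comparison} now gives
$$\frac{e^{b_R-K_1}}{(2K_1)^n}\,\mu(S_R)\leq\int_{\{w<v\}}(dd^cv)^n\leq\int_{\{w<v\}}(dd^cw)^n\leq\frac{C_3}{R^n}.$$
By (\ref{goodset}), this means $e^b(aR)^{-n-\nu}R^\nu\leq C_4R^{-n}$. The powers of $R$ cancel, and the proposition follows.
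\end{proof}

\begin{theo}\label{rate}
Let $\lambda=d^{1/n}$. Then $\kappa=\lambda^{n+\nu}$. For a suitable Hermitian norm on $\bC^M$, there are $R_1$ and $C$ such that on $\{\tau\geq R_1\}$ we have $|f(z)|\leq|z|/2$ and
\begin{equation}\label{eqrate}
C^{-1}\lambda^k\tau\leq\tau\circ f^k\leq C\lambda^k\tau\qquad\text{for all }k\geq0 .
\end{equation}
\end{theo}

\begin{proof}
For the moment, define $\lambda=\kappa^{1/(n+\nu)}$.

\emph{Asymptotic bounds.} By (\ref{kappa}), both
$$\psi\circ f^k+k\log\kappa-1\qquad\text{and}\qquad q\mapsto\max_{f^k(p)=q}\psi(p)-k\log\kappa-1$$
are subsolutions near $x$. They satisfy the hypothesis of Proposition \ref{maximal}, with $K$ independent of $k$, for
$$(\sigma,b)=(\tau\circ f^k,\ k\log\kappa)\qquad\text{and}\qquad(\sigma,b)=(\sigma_k,\ -k\log\kappa),$$
where $\sigma_k(q)=\min_{f^k(p)=q}\tau(p)$.

We must check that $\sigma_k$ is a weight. Let $e_{ij}(q)$ be the $j$-th elementary symmetric function of the values of $z_i$ on the fibre over $q$. By normality, $e_{ij}\in\fm$. Moreover $\max_p|z_i(p)|\asymp\max_j|e_{ij}(q)|^{1/j}$. So we can take $l=(d^k)!$ and the functions $e_{ij}^{l/j}$.

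Proposition \ref{maximal} therefore gives $c>0$, independent of $k$, such that
\begin{equation}\label{asym}
\liminf_{p\to x}\frac{\tau\circ f^k}\tau\geq c\lambda^k,\qquad\liminf_{q\to x}\frac{\sigma_k}\tau\geq c\lambda^{-k}.
\end{equation}
The second inequality means that $\limsup(\tau\circ f^k)/\tau\leq\lambda^k/c$.

The Monge--Amp\`ere mass of $-\tau\circ f^k$ at $x$ is $d^k$ times that of $-\tau$. The comparison theorem for Lelong numbers \cite{Dem93} thus gives $(c\lambda^k)^n\leq d^k\leq(\lambda^k/c)^n$ for all $k$. Hence $\lambda^n=d$, and in particular $\lambda>1$.

\emph{Contraction.} By (\ref{asym}), for each $j$ the components of $f^k$ lie in the integral closure of $\fm^j$ once $k$ is large. For large $j$ this closure is contained in $\fm^2$. So the differential of $f$ on $\bC^M$ is nilpotent. Choose a Hermitian norm for which it has norm less than $1/2$. This changes $\tau$ by a bounded function. After increasing $R_0$, we have $|f(z)|\leq|z|/2$ on $U_{R_0}$, and $f:U_{R_0}\to U_{R_0}$ is \'etale.

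\emph{Uniform bounds.} Lemma \ref{schwarz} and (\ref{asym}) give $\tau\circ f^k\geq c\lambda^k(\tau-R_0-C_1)$ on $U_{R_0}$. This is the lower bound in (\ref{eqrate}), with $R_1=2(R_0+C_1)$.

Let $T_k$ be the maximum of $\tau\circ f^k$ on $\{\tau=R_1\}$. The map $f^k:U_{R_1}\cap f^{-k}(U_{T_k})\to U_{T_k}$ is proper and \'etale. So $-\sigma_k$ extends to a continuous negative psh function on $U_{T_k}$, given by the same formula. Lemma \ref{schwarz} gives $\sigma_k\geq c\lambda^{-k}(\tau-T_k-C_1)$. It follows that
$$\tau\circ f^k\leq T_k+C_1+c^{-1}\lambda^k\tau\qquad\text{on }U_{R_1}.$$
Evaluating on the compact set $f(\{\tau=R_1\})\subset U_{R_1}$, we get $T_{k+1}\leq T_k+O(\lambda^k)$. Hence $T_k=O(\lambda^k)$, which proves the upper bound.
\end{proof}

\section{Proof of Theorem \ref{thma}}

Since $|f^k(z)|\leq2^{-k}|z|$, the product $\prod_{k\geq0}(J_f\circ f^k)/J_f(x)$ converges to a unit. We multiply $\Theta$ by this unit. From now on $J_f$ is constant, and $f^*\mu=\kappa\mu$.

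\subsection*{Step 1: Making $f$ invertible}
For large $T$, the sets $U_T'=U_{R_1}\cap f^{-1}(U_T)$ are coverings of degree $d$ of $U_T$. They form a basis of punctured neighbourhoods of $x$. They are connected, since each component accumulates at $x$ and $X$ is normal. The inclusions between them are homotopy equivalences, because this holds for the $U_T$. The two bases are interlaced, so all inclusions between members of either one induce isomorphisms on fundamental groups.

Let $\Gamma$ be this fundamental group, and denote universal covers by a tilde. Then $f$ induces an injective homomorphism $\alpha:\Gamma\to\Gamma$ whose image has index $d$. It lifts to a biholomorphism $F:\tU_T'\to\tU_T$ with $F\gamma=\alpha(\gamma)F$.

Fix $R$ so large that $U:=U_R$ lies in one of the $U_T'$. Then $F:\tU\to\tU$ is injective, and its image contains $\tU_{T_0}$ for some $T_0$. Let $\Omega$ be the direct limit of
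$$\tU\xrightarrow{F}\tU\xrightarrow{F}\cdots .$$
It is a simply connected complex manifold containing $\tU$. The map $F$ extends to an automorphism of $\Omega$, and $\Omega$ is the increasing union of the sets $\Omega_k=F^{-k}\tU$. An element $\gamma\in\Gamma$ acts on $\Omega_k$ by $F^{-k}\alpha^k(\gamma)F^k$. This defines a free and properly discontinuous action on $\Omega$. The groups $\Gamma_k=F^{-k}\Gamma F^k$ increase with $k$, and $[\Gamma_k:\Gamma]=d^k$.

Let $\theta$ be an $r$-th root of $\Theta$ on $\tU$. It satisfies $F^*\theta=j\theta$ for a constant $j$ with $|j|^2=\kappa$. This relation extends $\theta$ to a holomorphic volume form on $\Omega$, and $\theta^r$ is invariant under every $\Gamma_k$.

\subsection*{Step 2: An invariant K\"ahler potential}

\begin{lemm}\label{potential}
There is a smooth strictly psh function $\varphi$ on $\Omega$ such that:
\begin{itemize}
\item[(1)] $\omega=dd^c\varphi$ is invariant under $\Aut(\Omega)$;
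\item[(2)] $\varphi$ is invariant under every $\Gamma_k$, and $\varphi\circ F=\varphi-\log\kappa$;
\item[(3)] $\varphi:\Omega/\Gamma\to\bR$ is proper;
\item[(4)] $\varphi=-(n+\nu)\log\tau+O(1)$ on $\tU$, and $\varphi$ is bounded below outside $\tU$.
\end{itemize}
\end{lemm}

\begin{proof}
The functions $g_k=-\lambda^{-k}\tau\circ F^k$ are psh and $\Gamma_k$-invariant on $\Omega_k$. By (\ref{eqrate}), we have $g_l\asymp g_k$ on $\Omega_k$, uniformly in $l\geq k$. Let $g$ be the upper semicontinuous regularization of $\limsup g_k$. It is a negative, locally bounded, $\Gamma$-invariant psh function on $\Omega$, with
$$g\circ F=\lambda g,\qquad g\asymp g_k\ \text{ on }\Omega_k .$$
If $p\in\Omega_k\setminus\Omega_{k-1}$, then $F^kp\notin F(\tU)$, so $\tau(F^kp)\leq T_0$. Hence $g$ is bounded outside $\tU$. There is thus $T>0$ such that
$$\{g<-T\}\subset S:=\{p\in\tU:\tau\geq R+1\}.$$

Each set $S\cap\{\tau\leq R'\}$ is compact modulo $\Gamma$. Since $g$ is locally bounded, it follows that $S$ is closed in $\Omega$. Next let $0<a<b$. A large power $F^k$ maps $\{a\leq-g\leq b\}$ into some $S\cap\{\tau\leq R'\}$, and $F^k\Gamma F^{-k}$ has finite index in $\Gamma$. So $\{a\leq-g\leq b\}$ is relatively compact modulo $\Gamma$. In particular, the group generated by $\Gamma$ and $F$ acts cocompactly on $\Omega$.

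Define $\beta=\max(|z|^2-T-2,\,g)$ on $\tU$, and $\beta=g$ outside $S$. The two definitions agree on the overlap. So $\beta$ is a bounded psh function on $\Omega$, which is smooth and strictly psh where $g<-T-2$. Composing with a power of $F$, we obtain for each $p\in\Omega$ a bounded psh function $\beta_p$ on $\Omega$ that is smooth and strictly psh near $p$.

The existence of the Bergman metric now follows by a standard argument (compare \cite{CZ02}). Take coordinates $\zeta$ centred at $p$ and a cut-off function $\chi$ with small support, equal to $1$ near $p$. For large $A$, the weight $A\beta_p+(n+1)\chi\log|\zeta|^2$ is psh, bounded above, and strictly psh on the support of $\chi$. Each $\Omega_k\simeq\tU$ carries a complete K\"ahler metric, namely $dd^c(|z|^2-\log(\tau-R))$. The $L^2$ estimates of \cite{Dem82} thus give holomorphic $n$-forms on $\Omega_k$ with any prescribed $1$-jet at $p$, and with $L^2$ norm bounded independently of $k$. A subsequence converges to such a form on $\Omega$.

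Hence the Bergman kernel form of $\Omega$ can be written as $e^\varphi|\theta|^2$, with $\varphi$ smooth and strictly psh. Its invariance gives (1) and (2). The function $\varphi+(n+\nu)\log(-g)$ is locally bounded and invariant under $\Gamma$ and $F$, hence bounded. This gives (3) and (4).
\end{proof}

By (1), $\Aut(\Omega)$ is a closed group of isometries. It is therefore a Lie group acting properly on $\Omega$.

\subsection*{Step 3: The nilpotent group}
Let $G_0$ be the closure of $\bigcup\Gamma_k$ in $\Aut(\Omega)$, and let $N$ be its identity component. Then $G_0$ preserves $\varphi$ and $\theta^r$, and $N$ preserves $\theta$. Both groups are normalized by $F$. The group $G$ generated by $G_0$ and $F$ is closed, contains $G_0$ as an open subgroup, and acts cocompactly on $\Omega$. Put
$$\Lambda=\Gamma\cap N,\qquad\Lambda_k=\Gamma_k\cap N=F^{-k}\Lambda F^k.$$

\begin{lemm}\label{nilpotent}
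We have $G_0=\Gamma N$. The group $N$ is nilpotent, and $\Lambda$ is a cocompact lattice in $N$. Moreover $[\Lambda_k:\Lambda]=d^k$, and $\bigcup\Lambda_k$ is dense in $N$.
\end{lemm}

\begin{proof}
The group $G_0$ acts properly on a level set of $\varphi$, and $\Gamma$ acts cocompactly on it. So $\Gamma$ is cocompact in $G_0$, and the open subgroup $\Gamma N$ has finite index. Its conjugates $\Gamma_kN$ contain it and have the same index, so they are equal to it. Thus $\Gamma N$ is closed and contains every $\Gamma_k$, whence $\Gamma N=G_0$. The assertions on $\Lambda$ and $\Lambda_k$ follow, since $N$ is open in $G_0$.

By (Z), all iterated commutators of length $\dim N+1$ are trivial on the dense subset $O\cap\bigcup\Lambda_k$ of $O$. So they are trivial on $O$, and $N$ is nilpotent.
\end{proof}

We regard the Lie algebra $\fn$ of $N$ as an algebra of real holomorphic vector fields on $\Omega$. Let $\fz$ be its centre, and let $J$ be the complex structure of $\Omega$. Fix coordinate balls $Q'\Subset Q\Subset\tU$, and use the norm $\|\xi\|=\max_{\overline{Q'}}|\xi|$ on $\fn$.

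\begin{lemm}\label{systole}
There is $c>0$ such that $\|\xi\|\geq c\lambda^{-k}$ whenever $\xi\neq0$ and $\exp\xi\in\Lambda_k$.
\end{lemm}

\begin{proof}
Let $\rho$ be the density of the Euclidean volume of $X\subset\bC^M$ with respect to $\mu$. Then $\rho^r\asymp\sum_{|I|=n}|dz_I^{\otimes r}/\Theta|^2$. These holomorphic functions have no common zero outside $x$, so $\rho\geq e^{-C\tau}$ by the Nullstellensatz.

The squared Euclidean Jacobian of $f^k$ is $\kappa^k(\rho\circ f^k)/\rho$. By (\ref{eqrate}), it is at least $e^{-C\lambda^k}$ on $Q$. By Cauchy's inequalities, the differential of $z\circ F^k$ is bounded on $Q$, uniformly in $k$. So its smallest singular value on $Q$ is at least $e^{-C'\lambda^k}$.

Let $\varepsilon=\|\xi\|$ and $\eta=\xi/\varepsilon$. Choose $p\in\overline{Q'}$ with $|\eta(p)|=1$. The complex integral curve $\Phi(s)$ of $\eta$ through $p$ stays in $Q$ on a square $|\operatorname{Re}s|,|\im s|<\delta$, where $\delta$ is uniform. We may assume $\varepsilon<\delta$.

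The map $z\circ F^k$ is $\Gamma_k$-invariant, so $h=z\circ F^k\circ\Phi$ satisfies $h(s+\varepsilon)=h(s)$. Hence $h$ extends to a periodic holomorphic map on the strip $|\im s|<\delta$, with $|h|\leq1$. Its $l$-th Fourier coefficient has norm at most $e^{-2\pi|l|\delta/\varepsilon}$. We obtain
$$e^{-C'\lambda^k}\leq|h'(0)|\leq C''e^{-\delta/\varepsilon},$$
and so $1/\varepsilon=O(\lambda^k)$.
\end{proof}

\subsection*{Step 4: The orbits are coisotropic}

\begin{prop}\label{coisotropic}
Let $m=\dim\fz$. Then $m\geq1$, $\dim\fn=2n-m$ and $|\det(\Ad F|_\fz)|=\lambda^m$. The group $N$ acts freely, and for every $p\in\Omega$ there is an orthogonal decomposition
\begin{equation}\label{split}
T_p\Omega=\fn(p)\oplus J\fz(p).
\end{equation}
\end{prop}

\begin{proof}
Put $D=\dim\fn$. It is positive, because $[\Lambda_k:\Lambda]=d^k$. Apply (M) to the preimage of $\Lambda$ in the universal cover of $N$. This gives a lattice $\fl\subset\fn$, and we put $\fl_k=(\Ad F)^{-k}\fl$. Then $\exp\fl_k\subset\Lambda_k$ and $[\fl_k,\fl_k]\subset\fl_k$. Also
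$$|\det\Ad F|=[\Lambda_1:\Lambda]=\lambda^n.$$

Let $\xi_1,\dots,\xi_D\in\fl_k$ be independent vectors realizing the successive minima. By Minkowski's second theorem and Lemma \ref{systole},
\begin{equation}\label{minima}
\prod_i\|\xi_i\|\asymp\lambda^{-nk},\qquad\|\xi_i\|\geq c\lambda^{-k},\qquad\max_i\|\xi_i\|\xrightarrow[k\to\infty]{}0 .
\end{equation}
For the last assertion, note that the sets $\exp^{-1}(\Lambda_k)$ increase to a dense subset of $\fn$, and that a fixed integer multiple of $\exp^{-1}(\Lambda_k)$ lies in $\fl_k$. The first two assertions give $D\geq n$.

Stabilizers in $N$ are compact, so they lie in the maximal compact torus of the centre. This torus has countably many subtori, and each non-trivial one has a nowhere dense fixed set. So there is a point $p$ at which $\fn\to T_p\Omega$ is injective. Since $d^c\varphi$ is $N$-invariant,
\begin{equation}\label{moment}
\omega(\xi,\eta)=d^c\varphi([\xi,\eta])\qquad\text{for }\xi,\eta\in\fn .
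\end{equation}

The subspace $\fn(p)$ has codimension $2n-D$, so $\omega$ has rank at least $2(D-n)$ on it. Hence there are $D-n$ disjoint pairs $\{i,j\}$ with $\omega_p(\xi_i,\xi_j)\neq0$. For each of them, $[\xi_i,\xi_j]$ is a non-zero vector of $\fl_k$, by (\ref{moment}). Lemma \ref{systole} then gives
$$\|\xi_i\|\,\|\xi_j\|\gtrsim\lambda^{-k}.$$
By (\ref{minima}), the product of the norms of the remaining $2n-D$ vectors is $O(\lambda^{-(2n-D)k})$. So each of them has norm $O(\lambda^{-k})$.

If $\xi_i$ is one of these remaining vectors, then $\|[\xi_i,\xi_j]\|=o(\lambda^{-k})$ for every $j$. By Lemma \ref{systole}, these brackets vanish for large $k$. Thus $m\geq2n-D$. On the other hand, (\ref{moment}) shows that $\fz(p)$ lies in the $\omega$-orthogonal of $\fn(p)$. Therefore $m=2n-D$, and (\ref{split}) holds wherever $\fn\to T_p\Omega$ is injective. We have $m\geq1$ because $\fn$ is nilpotent and non-zero.

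We have also shown that all successive minima of $\fl_k\cap\fz$ are comparable to $\lambda^{-k}$. This gives $|\det(\Ad F|_\fz)|=\lambda^m$.

It remains to prove that the action is free. The holomorphic functions $\theta(\eta_1,\dots,\eta_n)$, with $\eta_i\in\fn$, span a quotient of the $N$-module $\bigwedge^n\fn_\bC$. This quotient is non-zero by (\ref{split}). Being unipotent, it contains a non-zero invariant function. That function is constant, because $\fn(p)+J\fn(p)=T_p\Omega$ on an open set. Hence $\fn(p)+J\fn(p)=T_p\Omega$ for every $p$.

An element of $N$ fixing $p$ is central. So its differential is the identity on $\fn(p)$, and therefore on $T_p\Omega$. Since it is an isometry, it is trivial.
\end{proof}

\subsection*{Step 5: The cone}
Put $V=\fz$ and $\cB=\Omega/N$. Then $\cB$ is a simply connected manifold of dimension $m$. The vector fields $J\xi$, for $\xi\in V$, commute with each other and with $\fn$. By (\ref{split}), they span a flat connection on the principal bundle $\Omega\to\cB$. Hence there is a horizontal section, $\Omega\simeq N\times\cB$, and $N$ is simply connected.

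The same vector fields descend to a commuting frame on $\cB$. So there is a local diffeomorphism $y:\cB\to V$ with $dy(J\xi)=\xi$. The group $G$ acts on $\cB$ by maps that are affine in $y$, with linear part $\Ad|_V$. The function $\varphi$ descends to $\cB$. Its Hessian $D^2\varphi$ in the coordinate $y$ is positive definite, because $\xi\varphi=0$ and $\xi^2\varphi+(J\xi)^2\varphi>0$ for $\xi\neq0$. Both $d\varphi$ and $D^2\varphi$ are $G$-invariant.

The convexity argument in the next lemma goes back to Koszul \cite{Kos65}.

\begin{lemm}\label{cone}
After a translation, $y$ is a diffeomorphism onto an open convex cone $\cC$ containing no line. Moreover $\varphi\to+\infty$ at every point of $\partial\cC$.
\end{lemm}

\begin{proof}
By cocompactness, there is $\delta>0$ such that an affine segment in $\cB$ with initial velocity $v$ exists up to time $1$ whenever $D^2\varphi(v,v)\leq\delta^2$. Along a segment with finite maximal interval of existence $[0,T)$, we thus have $\varphi''(s)\geq\delta^2(T-s)^{-2}$. So $\varphi\to+\infty$ along it.

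Fix a point of $\cB$. Let $\cC\subset V$ be the domain of the affine exponential map $\mathrm{Exp}$ at this point, and let $\phi=\varphi\circ\mathrm{Exp}$. The set $\cC$ is open and star-shaped. Suppose that $v_j\to v\in\partial\cC$. The segment with velocity $v$ has maximal time $T\leq1$. For $s<T$, convexity gives $\phi(sv)\leq\max(\phi(0),\liminf\phi(v_j))$. Letting $s\to T$, we see that $\phi\to+\infty$ at $\partial\cC$.

It follows that the set of pairs of points of $\cC$ joined by a segment in $\cC$ is closed in $\cC\times\cC$, as well as open. So $\cC$ is convex. It also follows that $\mathrm{Exp}(\cC)$ is closed in $\cB$, as well as open. So $\mathrm{Exp}$ is a diffeomorphism onto $\cB$, inverse to $y$ up to a translation.

By cocompactness, $d\varphi\otimes d\varphi\leq A\,D^2\varphi$ for some $A>0$. Then $e^{-\varphi/A}$ is positive and concave, so it is constant on any line contained in $\cC$. As $\varphi$ is strictly convex, there is no such line. Finally, the discrete group $G/N$ acts properly and cocompactly on $\cC$. By (V), $\cC$ is a cone, and we put its vertex at $0$.
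\end{proof}

\subsection*{Step 6: The Siegel domain}
Fix a horizontal section $s:\cC\to\Omega$ and a point $p\in s(\cC)$. Put
$$W=\{b\in\fn:\ J(b(p))\in\fn(p)\}.$$
By (\ref{split}), $W(p)$ is the orthogonal complement of $\fz(p)\oplus J\fz(p)$, so $\fn=V\oplus W$. Define a complex structure $I$ on $W$ by $(Ib)(p)=J(b(p))$. The flows of the $J\xi$, for $\xi\in V$, are holomorphic and commute with $\fn$. Hence $W$ and $I$ do not depend on the choice of $p\in s(\cC)$.

The space
$$\fq=\{\xi+i\eta\in\fn_\bC:\ \xi(p)+J\eta(p)=0\}=\{b+iIb:\ b\in W\}$$
is a Lie subalgebra, because it corresponds to holomorphic vector fields vanishing at $p$. So $I$ is an integrable complex structure on $\fn/\fz$. By (\ref{moment}), $\omega_p$ induces a closed $2$-form on $\fn/\fz$, which is positive of type $(1,1)$.

The quotient of $N$ by its centre therefore has an invariant K\"ahler metric. It also has a cocompact lattice, so it is abelian by (K). Thus $[\fn,\fn]\subset V$. Then $[\fq,\fq]\subset\fq\cap V_\bC=0$, which gives $[Ib,Ib']=[b,b']$ on $W$. Consequently there is a unique Hermitian map $H:W\times W\to V_\bC$ with
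$$[b,b']=-4\im H(b,b').$$

Define $\cD$ from $\cC$ and $H$ as in the Set-up. The vector fields $(a+2iH(w,b),\,b)$ on $\cD$ have the same brackets as the elements $a+b$ of $\fn$. Since $N$ is simply connected, it is identified with the group $N$ of the Set-up. The map
$$\Omega\to\cD,\qquad u\cdot s(y)\mapsto u\cdot(iy,0),\qquad u\in N,\ y\in\cC,$$
is an $N$-equivariant diffeomorphism. Along $s(\cC)$, its differential sends $a$, $Ja$ and $b$ to $(a,0)$, $(ia,0)$ and $(0,b)$. So it is complex linear there, and everywhere by equivariance. We identify $\Omega$ with $\cD$.

We still have to check the positivity of $H$. The function $w\mapsto\varphi(y-H(w,w))$ is strictly psh near $0$. Hence $d\varphi_y(H(b,b))<0$ for all $y\in\cC$ and $b\neq0$. So $H(b,b)\neq0$, and $\varphi$ decreases along every ray with direction $H(b,b)$. By Lemma \ref{cone}, such a ray cannot leave $\cC$. Therefore $H(b,b)\in\overline\cC\setminus\{0\}$, and $\cD$ is a Siegel domain.

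\subsection*{End of proof}
We first show that $G\subset N\rtimes L$. An element $\gamma\in G$ normalizes $N$, so it permutes the horizontal sections. After composing with an element of $N$, we may assume that it preserves $s(\cC)$. It acts on $\cC$ by an affine automorphism. This fixes the vertex, so it equals $A=\Ad\gamma|_V$. Moreover $\Ad\gamma$ preserves $W$, $I$ and the bracket. Thus $(A,A')\in L$, where $A'=\Ad\gamma|_W$. The maps $\gamma$ and $(A,A')$ agree on $s(\cC)$ and induce the same automorphism of $N$. So they are equal.

The group $\Gamma$ preserves the lattice $\fl\cap V$, hence it preserves $t$. By Proposition \ref{coisotropic}, $t\circ F=\lambda t$. So $\varphi+(n+\nu)\log t$ is $G$-invariant, and therefore bounded. Lemma \ref{potential}(3) now shows that $\Gamma$ acts cocompactly on the level sets of $t$. Lemma \ref{potential}(4) shows that $t\asymp\tau$ on $\tU$, and that $\{t>c\}\subset\tU$ for large $c$. Thus $(X,x)$ is a cusp, and $f$ is induced by $F$.

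Finally, $\theta$ and the standard volume form of $V_\bC\times W$ are both $N$-invariant. Their ratio is an $N$-invariant holomorphic function, hence a constant. If $(A,A')$ is the linear part of $F$, then
$$\lambda^{n+\nu}=\kappa=|\det A|^2\,|{\det}_\bC A'|^2=|\det A|\cdot|\det\Ad F|=\lambda^{m+n}.$$
So $m=\nu$. \qed

\section{Proof of Theorems \ref{thmb} and \ref{thmc}}

For $q>0$, let $\delta_q(v,w)=(q^2v,qw)$. It is a central element of $L$. We write $\lin:N\rtimes L\to L$ for the projection.

\begin{lemm}\label{lang}
Let $\alpha$ be an automorphism of $N$ whose differential does not have the eigenvalue $1$. Then $u\mapsto\alpha(u)u^{-1}$ and $u\mapsto u^{-1}\alpha(u)$ are bijections of $N$. If $\alpha$ is rational, they restrict to bijections of $N_\bQ$.
\end{lemm}

\begin{proof}
The equation $\alpha(u)u^{-1}=u_0$ determines the class of $u$ in $N/V$, by inverting $\alpha-1$ on $N/V$. It then determines the central part of $u$, by inverting $\alpha-1$ on $V$. Both operations preserve rational points if $\alpha$ is rational. The second map is treated in the same way.
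\end{proof}

\begin{proof}[Proof of Theorem \ref{thmb}]
Suppose that $(X,x)$ has a non-invertible endomorphism. We keep the notation of the previous section and verify condition (3) of Definition \ref{defcusp}.

The group $L^1=\{(A,A')\in L:|\det A|=1\}$ acts properly on $\{t=1\}\subset\cC$. Its subgroup $\Gamma^1=\lin(\Gamma)\simeq G_0/N$ is discrete and acts cocompactly on this set. So $\Gamma^1$ is a cocompact lattice in $L^1$. It is finitely generated, because $\Gamma$ is the fundamental group of the link.

Since $F$ normalizes $G_0$, the element $\ell=\lin(F)\,\delta_{\lambda^{-1/2}}\in L^1$ normalizes $\Gamma^1$. The normalizer of $\Gamma^1$ in $L^1$, taken modulo $\Gamma^1$, is a compact group. Hence there are $k_j\to\infty$ and $\gamma_j\in\Gamma$ such that
$$\ell_j=\lin(\gamma_j)\,\ell^{k_j}\longrightarrow1 .$$
The commutators of $\ell_j$ with a finite generating set of $\Gamma^1$ lie in $\Gamma^1$ and tend to $1$. So $\ell_j$ centralizes $\Gamma^1$ for large $j$.

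Fix a large $j$. Put $F'=\gamma_jF^{k_j}$ and $q=\lambda^{k_j/2}$. Then $F'\Gamma F'^{-1}\subset\Gamma$, and $\lin(F')=\ell_j\delta_q$ centralizes $\Gamma^1$. Its eigenvalues have modulus between $q^2/2$ and $2q^2$ on $V$, and between $q/2$ and $2q$ on $W$. By Lemma \ref{lang}, we may conjugate $\Gamma$ and $F'$ by one element of $N$ so that $F'\in L$.

Let $\alpha$ be the conjugation by $F'$ on $N$. It maps $\Lambda$ into $\Lambda$, so it is rational. Let $P$ be the characteristic polynomial of its differential on $\fn/V$. Then $P$ has rational coefficients, and $W=\ker P(\alpha)$ because the spectra on $V$ and $W$ are disjoint. So $W$ is rational.

Now let $\gamma=u\lin(\gamma)\in\Gamma$, with $u\in N$. Since $F'$ commutes with $\lin(\gamma)$,
$$\alpha(u)u^{-1}=F'\gamma F'^{-1}\gamma^{-1}\in\Gamma\cap N=\Lambda .$$
By Lemma \ref{lang}, $u\in N_\bQ$. Thus $(X,x)$ is a $\bQ$-cusp.

Conversely, let $(X,x)$ be a $\bQ$-cusp. Choose finitely many generators $\gamma_i=\exp(a_i+b_i)\lin(\gamma_i)$ of $\Gamma$, with $a_i\in V$ and $b_i\in W$. By condition (3), the $a_i$ and $b_i$ are rational. Choose an integer $e\geq1$ such that all $\exp(ea_i)$ and $\exp(eb_i)$ lie in $\Lambda$, and put $q=e+1$. Then
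$$\delta_q\gamma_i\delta_q^{-1}=\exp\big((q^2-1)a_i\big)\exp\big((q-1)b_i\big)\,\gamma_i\in\Gamma .$$
So $\delta_q\Gamma\delta_q^{-1}\subset\Gamma$. These two groups have the same image in $L$, so the index is
$$[\Lambda:\delta_q\Lambda\delta_q^{-1}]=q^{2m}q^{2(n-m)}=q^{2n}.$$
Hence $\delta_q$ induces a covering $\{t>c\}/\Gamma\to\{t>q^2c\}/\Gamma$ of degree $q^{2n}$. By normality, it extends to an endomorphism of $(X,x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmc}]
Let $f$ be the self-map, and let $\Sigma$ be the finite set of non-klt points of $Z$. The image of a klt point under $f$ is klt. Indeed, the pull-back of an adapted volume form is bounded by a multiple of an adapted volume form, and klt means that these forms have finite mass. So $f^{-1}(\Sigma)\subset\Sigma$.

Since $f$ is surjective and $\Sigma$ is finite, $f^{-1}(\Sigma)=\Sigma$ and $f$ permutes $\Sigma$. For some $k\geq1$, each $x\in\Sigma$ is then its own only preimage under $f^k$. The germ of $f^k$ at $x$ has degree $(\deg f)^k\geq2$, and Theorem \ref{thmb} applies.
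\end{proof}

\end{document}
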